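\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{convention}{Convention}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dl}{\mathfrak{l}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{The phase diagram of domino tilings\\ with independent random weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the dimer model on the square lattice with i.i.d.\ random edge weights, assuming only that their logarithms are integrable. We prove that the quenched surface tension is differentiable, as well as strictly convex, at every non-extremal slope. Hence, at any strength of the disorder, the phase diagram consists of one liquid region and at most four frozen regions. There is no gaseous phase, and the partially flat regions created by layered disorder do not occur. For independent weights whose law has period $m$, differentiability can fail only at slopes in $m^{-1}\Z^2$, exactly as for deterministic periodic weights. We also show that, for i.i.d.\ weights, macroscopic disagreement paths occur at every scale with probability bounded below independently of the law of the weights.
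\end{abstract}

\section{Introduction}

\subsection{Overview}

The large-scale behavior of a random domino tiling is governed by its surface tension $\sigma$, a convex function of the slope \cite{CKP}. For deterministic periodic weights, Kenyon, Okounkov and Sheffield \cite{KOS} computed $\sigma$ and classified the phases. In the interior of its domain $\sigma$ is strictly convex, and it is smooth except possibly at finitely many slopes determined by the period. These singular slopes are the gaseous phases, which produce facets in limit shapes.

Dimers with random weights have been studied rigorously only recently. Bufetov, Petrov and Zografos \cite{BPZ} and Zografos \cite{Z} found the limit shape and the fluctuations of the Aztec diamond when the weights vary in one direction. Moulard and Toninelli \cite{MT} showed that layered disorder can change the phase diagram: it creates open regions in which the free energy is constant in one magnetic field without being affine. They asked whether i.i.d.\ weights lead to the same thermodynamic phenomena. Duits and Van Peski \cite{DVP} introduced an integrable model with independent Gamma weights. All these works use exact formulas, which are not available for a general law of the weights.

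In this paper we determine the phase diagram for general i.i.d.\ weights. Our main result is that $\sigma$ is differentiable at every non-extremal slope. This excludes gaseous phases, and it also excludes the regions found in \cite{MT}.

We mention the closest earlier results. Without disorder, strict convexity holds for wide classes of random surfaces \cite{Sh,LT}, and Sheffield \cite{Sh} proved that smooth phases have slopes in the dual of the period lattice. With disorder, a variational principle for a related model was proved in \cite{KMT}. Bovier and K\"ulske \cite{BK}, following Aizenman and Wehr \cite{AW}, excluded rigid horizontal interfaces in a disordered solid-on-solid model. A tiling can also be viewed as a positive density of non-intersecting directed polymers. For a single path, differentiability of the shape function was a long-standing problem. It was recently proved for planar first-passage percolation with Gamma weights \cite{OAI} and for the corner growth model \cite{JRS}. We do not use these works. Our argument relies on the integrality of the height function.

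\subsection{The model}

We draw the square lattice diagonally. A \emph{cell} is a square $x+[0,1]^2$ with $x\in\Z^2$. The midpoints of the horizontal sides of cells are the black vertices, and those of the vertical sides are the white vertices. Each cell contains four edges, called $SW$, $SE$, $NW$, $NE$, which join the midpoints of consecutive sides. We identify the faces with the points of $\Z^2$ and the centers of the cells. We write $E(Q)$ for the set of edges in a square $Q$, and $Q_n=[0,n]^2$. The graph with edge set $E(Q_n)$ is the Aztec diamond of size $n$.

An edge $e$ has weight $e^{\omega_e}$. A finite set of edges $D$ has weight $e^{\omega(D)}$, where $\omega(D)=\sum_{e\in D}\omega_e$. Dimer coverings of a finite graph are sampled with probability proportional to their weight.

\begin{convention}\label{conv}
The variables $\omega_e$ are independent and $\E|\omega_e|<\infty$. Their joint law $\PP$ is invariant under $\Gamma=(m\Z)^2$, for some $m\geq1$. All squares have their corners in $\Gamma$.
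\end{convention}

The case $m=1$ contains all i.i.d.\ weights with integrable logarithm. It also allows a different law for each of the four types of edges, as in the homogeneous Gamma model of \cite{DVP}. The laws may be discrete or degenerate.

The \emph{height function} $h$ of a covering $D$ is an integer-valued function on faces, defined up to a constant. In the cell with lower left corner $x$ and center $z$,
\begin{equation}\label{height}
\begin{aligned}
h(z)-h(x)&=\one_{SW\in D}, & h(x+e_1)-h(z)&=\one_{SE\in D},\\
h(x+e_2)-h(z)&=\one_{NW\in D}, & h(x+e_1+e_2)-h(z)&=1-\one_{NE\in D}.
\end{aligned}
\end{equation}
The set of possible slopes is $\N=[0,1]^2$, and $\N^\circ$ denotes its interior. The \emph{surface tension} $\sigma(p)$ is minus the limit of $n^{-2}\log Z$, where $Z$ is the partition function on $Q_n$ with boundary heights $\lfloor p\cdot x\rfloor$. Its Legendre transform
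\[ F(B)=\max_{p\in\N}\,(B\cdot p-\sigma(p)) \]
is the free energy on the torus with magnetic field $B\in\R^2$ (see Theorem \ref{LLN}).

\subsection{Main results}

We state the results briefly here and give the precise versions in the sections indicated.

\begin{theorem}[Differentiability; Theorems \ref{LLN} and \ref{main}]
Under Convention \ref{conv}, $\sigma$ is strictly convex on $\N^\circ$ and differentiable at every $p\in\N^\circ\setminus m^{-1}\Z^2$. In particular, for i.i.d.\ weights $\sigma\in C^1(\N^\circ)$.
\end{theorem}

The exceptional set is needed, because deterministic periodic weights can have gaseous phases at these slopes \cite{KOS}. The layered model of \cite{MT} shows that independence cannot be replaced by ergodicity.

\begin{corollary}[Phase diagram; Corollary \ref{phase}]
Let $m=1$. The plane of magnetic fields is the disjoint union of an open liquid region and at most four convex frozen regions. The map $\nabla F$ is a homeomorphism from the liquid region onto $\N^\circ$. Every segment on which $F$ is affine lies in a frozen region.
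\end{corollary}

Our second theorem is a microscopic counterpart of the absence of gaseous phases.

\begin{theorem}[Long paths at every scale; Theorem \ref{paths}]
Let $m=1$ and $p\in\N^\circ$. Take two environments that agree in a box of size $r$ and are independent outside it, and sample a covering of slope $p$ in each. With probability at least $c\dist(p,\Z^2)$, their symmetric difference contains a path of diameter of order $r$ inside the box. The constant $c>0$ depends neither on $r$ nor on the law of the weights.
\end{theorem}

We do not prove the $(\log n)^2$ growth of the height variance that is predicted for i.i.d.\ weights (see \cite{DVP}). Nor do we obtain regularity of $\sigma$ beyond $C^1$.

The proof of differentiability goes as follows. Suppose that $\sigma$ has two supporting planes at $p$. From monomer correlations we construct a Gibbs measure of slope $p$ with two \emph{calibrations} of different slopes. They play the role of Busemann functions in first-passage percolation \cite{DH}. Together they prevent a disagreement path from returning to a suitable line far from where it left. Therefore resampling the environment on one side of the line changes the height increments along it only by a tight amount. Resampling both sides in turn shows that these increments have tight fluctuations. For an integer-valued mixing process this forces an integer mean increment, a mechanism that appears in \cite{AGL}.

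The paper is organized as follows. Section \ref{S2} recalls facts about height functions. Section \ref{S3} establishes the existence and strict convexity of $\sigma$ by adapting known arguments. Section \ref{S4} constructs the calibrations, and Section \ref{S5} proves differentiability. Section \ref{S6} treats long paths.

\section{Preliminaries}\label{S2}

\subsection{Height functions}

An integer-valued function on faces is a height function exactly when the four differences in \eqref{height} lie in $\{0,1\}$ in every cell. Hence maxima and minima of height functions are height functions. Given a height function $\xi$ and a square $Q$, we denote by $\xi^+$ and $\xi^-$ the largest and smallest height functions on $Q$ that agree with $\xi$ on $\partial Q$.

Call a Lipschitz function $f$ \emph{admissible} if $\nabla f\in\N$ almost everywhere. Setting $h=\lfloor f\rfloor$ on $\Z^2$ and $h(z)=\min(h(x+e_1),h(x+e_2))$ at the centers gives a height function $[f]$ with $|[f]-f|\leq2$. Let $p\in\N^\circ$ have distance $\kappa$ from $\partial\N$. Comparison with the admissible functions $p\cdot x\pm\kappa\dist(x,\partial Q)$ gives
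\begin{equation}\label{room}
\pm(\xi^\pm-\xi)(x)\geq\kappa\dist(x,\partial Q)-\osc_{y\in Q}(\xi(y)-p\cdot y)-C .
\end{equation}

Let $Z(Q,\xi)$ be the total weight, computed on $E(Q)$, of the height functions on $Q$ that agree with $\xi$ on $\partial Q$. Let $p(Q,\xi)$ be the average of $(\xi(x+e_1)-\xi(x),\,\xi(x+e_2)-\xi(x))$ over the cells of $Q$. It depends only on the boundary values of $\xi$. A square of side $n$ has at most $2^{4n}$ boundary values, up to constants.

A law $\mu$ on coverings of the plane is a \emph{Gibbs measure} for $\omega$ if, for every square $Q$, the conditional law of $D\cap E(Q)$ given the other edges is proportional to the weight. For a set of edges $A$ we write $\mu(A)$ for the probability that $A\subset D$.

\subsection{Pairs of coverings}

The symmetric difference $D\triangle D'$ of two coverings of the plane is a disjoint union of loops and bi-infinite paths. We orient the edges of $D$ from black to white and those of $D'$ from white to black. The function $h-h'$ jumps by one across these curves, with the larger value always on the same side. It does not change across other edges.

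Exchanging $D$ and $D'$ along a loop preserves the product of their weights, provided the two environments agree on the loop. This gives the following standard fact.

\begin{lemma}\label{swap}
Let $\mu,\mu'$ be Gibbs measures for environments that agree on a set of edges $A$, and let $K$ be a finite set of edges. Let $\mathcal E$ be the event that every component of $D\triangle D'$ meeting $K$ is a loop contained in $A$. Exchanging $D$ and $D'$ along these loops is an involution of $\mathcal E$ that preserves $\mu\otimes\mu'$. In particular, the restrictions of $\mu$ and $\mu'$ to $K$ are at total variation distance at most $1-\mu\otimes\mu'(\mathcal E)$.
\end{lemma}

\section{The Law of Large Numbers}\label{S3}

\subsection{Some technical lemmas}

We use two elementary facts about a deterministic family of height functions on $Q_n$, bounded by $Cn$, with total weight $Z$.

First, $\log Z$ is $1$-Lipschitz in each $\omega_e$. By truncation and the Efron--Stein inequality, $\E|\log Z-\E\log Z|=o(n^2)$, uniformly in the family.

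Second, suppose that a map into another family, of total weight $Z'$, changes at most $\delta n^2$ edges of each covering. Then
\begin{equation}\label{modify}
\E\log Z\leq\E\log Z'+\theta(\delta)n^2+o(n^2),\qquad\lim_{\delta\to0}\theta(\delta)=0 .
\end{equation}
Indeed, the multiplicity of the map is at most $Cn\sum_{j\leq\delta n^2}\binom{4n^2}{j}$. For any $K$, it changes the logarithm of a weight by at most $K\delta n^2+\sum_e|\omega_e|\one_{|\omega_e|>K}$.

For admissible $f$ on $[0,1]^2$, put $f_n=nf(\cdot/n)$. Let $Z_n(f,\varepsilon)$ be the total weight of the height functions on $Q_n$ with $|h-f_n|\leq\varepsilon n$. Let $Z_n^0(f,\varepsilon)$ be the part coming from those that agree with $[f_n]$ on $\partial Q_n$. The next lemma follows the scheme of \cite{CKP}.

\begin{lemma}\label{profile}
There is a continuous convex function $\sigma$ on $\N$ with the following properties.
\begin{enumerate}
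\item If $p\in\N^\circ$ and $\max_{Q_n}|\xi_n-p\cdot x|=o(n)$, then $n^{-2}\E\log Z(Q_n,\xi_n)\to-\sigma(p)$.
\item If $\nabla f\in\N^\circ$ a.e.\ and $\varepsilon>0$, then $\liminf_n n^{-2}\E\log Z_n^0(f,\varepsilon)\geq-\int\sigma(\nabla f)$.
\item For admissible $f$, $\lim_{\varepsilon\to0}\limsup_n n^{-2}\E\log Z_n(f,\varepsilon)\leq-\int\sigma(\nabla f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define the bounded function
\[ s(p)=\lim_{\varepsilon\to0}\limsup_{n}n^{-2}\E\log Z_n(p\cdot x,\varepsilon),\qquad p\in\N. \]
Let $p\in\N^\circ$, and let $h$ and $\xi$ be within $\varepsilon n$ of $p\cdot x$. The median of $h,\xi^-,\xi^+$ agrees with $\xi$ on $\partial Q_n$. By \eqref{room}, it differs from $h$ only within distance $C\varepsilon n/\kappa$ of $\partial Q_n$. Hence
\begin{equation}\label{clamp}
\E\log Z_n(p\cdot x,\varepsilon)\leq\E\log Z(Q_n,\xi)+\theta(C\varepsilon/\kappa)n^2+o(n^2).
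\end{equation}

We first prove 1 and 2 with $s$ in place of $-\sigma$. Choose a large $\ell$ with $\ell^{-2}\E\log Z_\ell(p\cdot x,\varepsilon)\geq s(p)-\varepsilon$, and let $p'$ be a point of $\ell^{-1}\Z^2$ nearest to $p$. Apply \eqref{clamp} in $Q_\ell$ with $\xi=[p'\cdot x]$. Fill $Q_n$ with translates of $Q_\ell$ having these boundary values, and use $\xi$ on the leftover strips. For large $n$ the resulting functions are counted in $Z_n(p\cdot x,2\varepsilon)$. So the upper limit in the definition of $s(p)$ can be replaced by a lower limit, and \eqref{clamp} gives the lower bound in 1.

For the upper bound in 1, let $p_n\in n^{-1}\Z^2$ be nearest to $p$. Tiling a much larger square with translates of $Q_n$ shows that $\limsup_n n^{-2}\E\log Z(Q_n,[p_n\cdot x])\leq s(p)$. By \eqref{room}, general boundary values $\xi_n$ can be joined to boundary values of this form on a concentric square of side $n+o(n)$. This proves 1.

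For 2, fix the values of $[f_n]$ on the boundaries of $k^2$ equal subsquares, with $k$ large. Rounding their corners to $\Gamma$ affects $o(n^2)$ edges. If $f$ is differentiable at $x$, apply \eqref{clamp} with $p=\nabla f(x)$ in the subsquare containing $nx$. Letting $n\to\infty$ and then $k\to\infty$, Fatou's lemma gives 2. The same subdivision, with $\varepsilon=k^{-2}$ and the reverse Fatou lemma, gives 3 with $s$ in place of $-\sigma$.

Apply 2 to functions whose gradient alternates between two values on thin parallel strips. This shows that $s$ is concave on $\N^\circ$. Since it is bounded, its restriction to $\N^\circ$ has a continuous extension to $\N$ \cite[Theorem 10.3]{Ro}. We call this extension $-\sigma$.

It remains to show that $s\leq-\sigma$ on $\partial\N$. Let $p_0=(\frac12,\frac12)$ and $g=[p_0\cdot x]$. For a height function $h$, set
\[ h_j=h+\lfloor(g-h+j)/k\rfloor,\qquad j=0,\dots,k-1 . \]
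Across any edge, the increment of $h_j$ is that of $h$ or that of $g$, and it differs from that of $h$ for at most one $j$. So each $h_j$ is a height function, and one of them differs from $h$ on at most $4n^2/k$ edges. By \eqref{modify}, $s(p)\leq s(p+(p_0-p)/k)+\theta(4/k)$. Now let $k\to\infty$.
\end{proof}

For a square $Q$ of side $n$, define
\[ R(Q)=\max_\xi\big(\log Z(Q,\xi)+n^2\sigma(p(Q,\xi))\big)_+ . \]
The admissible functions with $f(0)=0$ form a compact set. Cover it by finitely many neighborhoods given by part 3. Concentration, Jensen's inequality and the continuity of $\sigma$ then give
\begin{equation}\label{R}
\E R(Q_n)=o(n^2).
\end{equation}

\subsection{Surface tension and free energy}

Let $\mathbb T_L$ be the torus obtained by identifying opposite sides of $Q_L$. For $B\in\R^2$, let $a^B_e$ equal $B_1+B_2$, $B_1$, $B_2$, $0$ on edges of type $SW$, $SE$, $NW$, $NE$ respectively. Then $a^B(D)=L^2B\cdot p(Q_L,h)$. Let $Z_L(B)$ be the partition function of $\mathbb T_L$ for $\omega+a^B$.

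\begin{theorem}\label{LLN}
We have $L^{-2}\log Z_L(B)\to F(B)$ in $L^1$. The function $\sigma$ is strictly convex on $\N^\circ$.
\end{theorem}

\begin{proof}
The upper bound on $Z_L(B)$ follows from \eqref{R} by summing over boundary values. For the lower bound, use Lemma \ref{profile} with the periodic boundary values $[p_L\cdot x]$, where $p_L\in L^{-1}\Z^2$ and $p_L\to p\in\N^\circ$.

Now repeat the weights of $Q_L$ periodically, and let $F_L(B)$ be the free energy per cell of this periodic model. Cutting a large torus into copies of $Q_L$ gives
\[ L^{-2}\log Z(Q_L,[p_L\cdot x])+B\cdot p_L\leq F_L(B)\leq F(B)+L^{-2}R(Q_L)+C/L . \]
Hence, along a subsequence, $F_L\to F$ locally uniformly almost surely.

By \cite{KOS}, $F_L$ is the Ronkin function of a Harnack curve, up to an affine function and a rescaling that preserves the determinant of the Hessian. By \cite{MR}, the Monge--Amp\`ere measure of such a function is $\pi^{-2}$ times Lebesgue measure on the amoeba. Monge--Amp\`ere measures converge weakly under locally uniform convergence. Therefore $|\partial F(A)|\leq\pi^{-2}|A|$ for Borel sets $A$, where $\partial$ denotes the subdifferential and $|\cdot|$ the area. For compact $A\subset\N^\circ$ we have $A\subset\partial F(\partial\sigma(A))$, so $|\partial\sigma(A)|\geq\pi^2|A|$. By Alexandrov's theorem \cite{Al} (see also \cite{Mo}), a convex function of two variables whose Monge--Amp\`ere measure dominates a positive multiple of Lebesgue measure is strictly convex.
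\end{proof}

From now on $L$ runs through factorials, so that any fixed integer eventually divides $L$.

\begin{lemma}\label{slope}
Let $p\in\N^\circ$ and $B\in\partial\sigma(p)$. Let $\tilde\omega$ be random weights on $\mathbb T_L$ with $\E\|\tilde\omega-\omega\|_1=o(L^2)$. Sample $h$ with the weights $\tilde\omega+a^B$, and let $Q$ be a uniformly chosen square of side $\ell$ in $\mathbb T_L$. Then $\lim_{\ell\to\infty}\limsup_{L\to\infty}\E|p(Q,h)-p|=0$.
\end{lemma}

\begin{proof}
The function $I(q)=F(B)+\sigma(q)-B\cdot q$ is continuous and non-negative. By strict convexity it vanishes only at $p$. Partition the torus into squares $Q^i$ of side $\ell$. Summing first inside the squares gives
\[ \sum_D e^{\tilde\omega(D)+a^B(D)+\ell^2\sum_iI(p(Q^i,h))}\leq2^{4L^2/\ell}\exp\Big(L^2F(B)+\sum_iR(Q^i)+\|\tilde\omega-\omega\|_1\Big). \]
Divide by the partition function and apply Jensen's inequality. Averaging over the partitions, we get $\limsup_L\E I(p(Q,h))\leq C/\ell+\ell^{-2}\E R(Q_\ell)$. Now use \eqref{R}.
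\end{proof}

\section{Calibrations}\label{S4}

For a self-avoiding path $\gamma$ from a black vertex to a white vertex, let $\gamma^+$ be the set of its edges traversed from black to white, and $\gamma^-$ the set of its other edges.

\begin{definition}\label{cal}
Let $\mu$ be a law on coverings of the plane or of the torus. A function $\varphi$ on vertices, defined up to a constant, \emph{calibrates} $\mu$ for the weights $\omega$ if the following hold.
\begin{itemize}
\item For every edge $e=bw$ with $b$ black, $c_e:=\varphi(b)-\varphi(w)-\omega_e\geq0$.
\item For every black vertex $b$ and white vertex $w$,
\begin{equation}\label{calineq}
\sum_{\gamma:b\to w}\mu(\gamma^+)^2\,e^{c(\gamma^+)-c(\gamma^-)}\leq1 .
\end{equation}
\end{itemize}
\end{definition}

Taking a single edge in \eqref{calineq} gives $\mu(e)\leq e^{-c_e/2}$. By telescoping,
\begin{equation}\label{tele}
c(\gamma^+)-c(\gamma^-)=\varphi(b)-\varphi(w)-\omega(\gamma^+)+\omega(\gamma^-).
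\end{equation}

\subsection{Calibrations on the torus}

\begin{lemma}\label{toruscal}
For any weights on $\mathbb T_L$, the dimer measure has a calibration.
\end{lemma}

\begin{proof}
Let $Z$ be the partition function, and $Z(b,w)$ the partition function with $b$ and $w$ removed. The graph is connected, regular and bipartite, so $Z(b,w)>0$ by Hall's theorem. We claim that whenever $b'$ is adjacent to $w$,
\begin{equation}\label{triangle}
Z(b,w)\,e^{\omega_{b'w}}\,Z(b',w')\leq Z(b,w')\,Z .
\end{equation}
The proof is by superposition, as in \cite{Kuo}. Two matchings counted on the left, together with the edge $b'w$, form a multigraph with degree one at $b$ and $w'$ and degree two elsewhere. It consists of a path from $b$ to $w'$, doubled edges, and some number $j$ of cycles. This multigraph is counted exactly $2^j$ times on the right. It is counted at most $2^j$ times on the left, since after removing $b'w$ the alternation along each path is forced by its endpoints. This proves \eqref{triangle}.

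Fix a black vertex $b_0$ and set
\[ e^{\varphi(w)}=Z(b_0,w),\qquad e^{\varphi(b)}=\max_{w\sim b}Z(b_0,w)e^{\omega_{bw}} . \]
Then $c\geq0$, and \eqref{triangle} gives $Z(b,w)/Z\leq e^{\varphi(w)-\varphi(b)}$ for all $b,w$. Let $Z_\gamma$ be the partition function with the vertices of $\gamma$ removed. Splitting a superposition into its path and the rest gives $Z(b,w)Z=\sum_\gamma e^{\omega(\gamma)}Z_\gamma^2$. Since $\mu(\gamma^+)=e^{\omega(\gamma^+)}Z_\gamma/Z$, this reads
\[ \frac{Z(b,w)}{Z}=\sum_{\gamma:b\to w}\mu(\gamma^+)^2e^{\omega(\gamma^-)-\omega(\gamma^+)} . \]
Now \eqref{calineq} follows from \eqref{tele}.
\end{proof}

\subsection{One Gibbs measure with two calibrations}

Suppose that $\varphi$ has $\Gamma$-stationary integrable increments. Its \emph{slope} is the vector $\beta$ such that $\E[\varphi(v+x)-\varphi(v)]=\beta\cdot x$ for all $x\in\Gamma$ and all vertices $v$.

\begin{proposition}\label{two}
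Suppose that $\sigma$ is not differentiable at $p\in\N^\circ$. Then there is a $\Gamma$-stationary ergodic random quadruple $(\omega,\mu,\varphi^1,\varphi^2)$ such that:
\begin{enumerate}
\item $\omega$ has law $\PP$, and $\mu$ is a Gibbs measure for $\omega$;
\item $h(x)=p\cdot x+o(|x|)$ holds $\mu$-almost surely;
\item $\varphi^1$ and $\varphi^2$ both calibrate $\mu$, have integrable increments, and have different slopes $\beta^1\neq\beta^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take distinct $B^1,B^2\in\partial\sigma(p)$ and let $B^0$ be their midpoint. Each of $B^1,B^2$ provides a calibration, but a priori for a different measure. We first perturb the environment to make the two measures agree, using a penalization in the manner of Ekeland \cite{Ek}.

\emph{Step 1: perturbation.} Consider the function of the weights
\[ \Phi=\log Z_L(B^1)+\log Z_L(B^2)-2\log Z_L(B^0). \]
It is non-negative by the Cauchy--Schwarz inequality. Since $F$ is affine on $\partial\sigma(p)$, Theorem \ref{LLN} gives $\E\Phi(\omega)\leq\eta_L^2L^2$ for some positive $\eta_L\to0$. Let $\tilde\omega$ be a measurably chosen minimizer of $\Phi(\cdot)+\eta_L\|\cdot-\omega\|_1$. Then $\E\|\tilde\omega-\omega\|_1\leq\eta_LL^2$. Let $\mu^j$ be the dimer measure for $\tilde\omega+a^{B^j}$. Comparing $\tilde\omega$ with $\tilde\omega+\Delta$, we get for every function $\Delta$ on edges
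\begin{equation}\label{ekeland}
\mu^1\big[e^{\Delta(D)}\big]\,\mu^2\big[e^{\Delta(D)}\big]\geq e^{-\eta_L\|\Delta\|_1}\mu^0\big[e^{\Delta(D)}\big]^2 .
\end{equation}

\emph{Step 2: lifting.} Fix $j\in\{1,2\}$ and write $B=B^j$. Let $\varphi_{\mathbb T}$ calibrate $\mu^j$ for the weights $\tilde\omega+a^B$, and let $c$ be as in Definition \ref{cal}. Lift everything to the plane. There $a^B_{bw}=\lambda(b)-\lambda(w)$, where $\lambda$ equals $B_2x_1-B_1x_2$ at the left vertex of the cell $x$, and this number plus $B_1+B_2$ at its bottom vertex. So $\varphi^j=\varphi_{\mathbb T}-\lambda$ satisfies $c_{bw}=\varphi^j(b)-\varphi^j(w)-\tilde\omega_{bw}$. Translate all objects by one uniform element of $\Gamma/L\Z^2$. They become stationary, and $\varphi^j$ has slope $(-B_2,B_1)$.

Let $q_e$ equal $p_1p_2$, $p_1(1-p_2)$, $(1-p_1)p_2$, $(1-p_1)(1-p_2)$ on edges of type $SW$, $SE$, $NW$, $NE$. These numbers are positive and sum to one at each vertex. Put $J_e=q_e-\one_{e\in D}$, where $D$ is sampled from $\mu^j$. Write $\langle X\rangle=\sum_{e\in E(Q_m)}\E X_e$. Since $J$ sums to zero at each vertex of the torus, $\langle J(c+\tilde\omega+a^B)\rangle=0$. By Lemma \ref{slope}, $\langle Ja^B\rangle\to0$. Hence
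\begin{equation}\label{mass}
\langle qc\rangle=\langle\one_D\,c\rangle-\langle J\tilde\omega\rangle+o(1).
\end{equation}
We have $c_e\mu^j(e)\leq c_ee^{-c_e/2}\leq1$, so the right side is bounded. Thus each $c_e$ is bounded in $L^1$.

\emph{Step 3: the limit.} Take a joint subsequential limit in law of $\tilde\omega$, $\mu^0,\mu^1,\mu^2$ and the increments of $\varphi^1,\varphi^2$. The limit $\omega$ of $\tilde\omega$ has law $\PP$. The Gibbs property and the inequalities of Definition \ref{cal} pass to the limit. The increments of $\varphi^j$ are integrable by Fatou's lemma. By the ergodic theorem, a stationary height function has an asymptotic slope almost surely. Under $\mu^1$ and $\mu^2$ this slope is $p$, by Lemma \ref{slope}.

In the limit, \eqref{ekeland} holds without the factor $e^{-\eta_L\|\Delta\|_1}$ for all finitely supported $\Delta$. Let $K$ be a finite set of edges and $A\subset K$. Take $\Delta=t$ on $A$ and $\Delta=-t$ on $K\setminus A$, and let $t\to\infty$. With $\pi^j(A)=\mu^j[D\cap K=A]$, we get $\pi^1(A)\pi^2(A)\geq\pi^0(A)^2$. Hence $\sum_A\sqrt{\pi^1(A)\pi^2(A)}\geq1$, which forces $\pi^1=\pi^2$. Thus $\mu^1=\mu^2=:\mu$.

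\emph{Step 4: the slopes survive.} We claim that $\langle J(c+\omega)\rangle=0$ in the limit. Define $\bar h$ by \eqref{height} with $q$ in place of $\one_D$. Then $J$ gives the increments of $\bar h-h$ across edges, and $(\bar h-h)(x)=o(|x|)$. Regroup the sum
\[ \sum_{bw\in E(Q_n)}J_{bw}\,(\varphi^j(b)-\varphi^j(w)) \]
by faces. At an interior face, the coefficient of $\bar h-h$ is the sum of the increments of $\varphi^j$ around that face, which is zero. The boundary faces contribute at most $o(n)$ times a sum of $O(n)$ absolute increments of $\varphi^j$. So the whole sum is $o(n^2)$ in probability, and the ergodic theorem proves the claim.

Both terms on the right of \eqref{mass} converge to their values in the limit. Indeed, $c_e\mu^j(e)$ is bounded and $\tilde\omega_e$ is uniformly integrable. By the claim, $\langle qc\rangle$ also converges to its value in the limit. Since all $q_e$ are positive, Fatou's lemma shows that the same holds for each $\E c_e$. So in the limit $\varphi^j$ still has slope $(-B^j_2,B^j_1)$.

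Finally, decompose the law of $(\omega,\mu,\varphi^1,\varphi^2)$ into ergodic components. In almost all of them $\omega$ has law $\PP$, because $\PP$ is ergodic. The two slopes differ on a set of components of positive measure, and we choose one of these.
\end{proof}

\section{Differentiability of the surface tension}\label{S5}

\begin{theorem}\label{main}
Under Convention \ref{conv}, if $\sigma$ is not differentiable at $p\in\N^\circ$, then $p\in m^{-1}\Z^2$.
\end{theorem}

We fix such a $p$ and the quadruple of Proposition \ref{two}. At least two of the vectors $x\in\{(m,0),(0,m),(m,m)\}$ satisfy
\[ \tau:=|(\beta^1-\beta^2)\cdot x|>0, \]
and any two of these three vectors generate $\Gamma$. So it suffices to fix one such $x$ and prove that $p\cdot x\in\Z$.

For every vertex $v$, almost surely
\begin{equation}\label{line}
\varphi^j(v+nx)-\varphi^j(v)=n\,\beta^j\cdot x+o(|n|).
\end{equation}
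Indeed, the limit given by Birkhoff's theorem does not depend on $v$, so it is $\Gamma$-invariant and hence constant.

Let $\dl$ be a simple bi-infinite path of adjacent faces that contains $0$ and is invariant under translation by $x$. It splits the vertices into two half-planes $V^+$ and $V^-$.

By a \emph{pair} we mean any coupling of two copies $(\omega,\mu,\varphi^1,\varphi^2)$ and $(\omega',\mu',\varphi'^1,\varphi'^2)$ of the quadruple, together with conditionally independent samples $D$ from $\mu$ and $D'$ from $\mu'$. We write $u=h-h'$. A path in $D\triangle D'$ is \emph{clean} if $\omega=\omega'$ on its edges.

\subsection{Disagreement paths}

\begin{lemma}\label{arcs}
In any pair, the following holds almost surely for every $r$. There are only finitely many integers $n\leq0\leq n'$ such that a clean path joins a vertex within distance $r$ of $nx$ to a vertex within distance $r$ of $n'x$. In particular, an infinite clean path has finitely many vertices within any given distance of $\dl$.
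\end{lemma}

\begin{proof}
Condition on the two quadruples. Let $\varphi$ calibrate $\mu$, let $\varphi'$ calibrate $\mu'$, and put $\psi=\varphi-\varphi'$. Fix non-adjacent $b$ and $w$, and consider paths $\gamma:b\to w$ on which $\omega=\omega'$. Write $s(\gamma)=c(\gamma^+)-c(\gamma^-)$, and define $s'(\gamma)$ in the same way from $c'$. By \eqref{tele},
\[ s'(\gamma)-s(\gamma)=\psi(w)-\psi(b). \]
Remove the two end edges of $\gamma$ and reverse it. This gives a path $\hat\gamma$ from a neighbor of $w$ to a neighbor of $b$, with $\hat\gamma^+=\gamma^-$. Since $c'\geq0$, we have $s'(\hat\gamma)\geq-s'(\gamma)$. So \eqref{calineq} gives
\[ \sum_\gamma\mu(\gamma^+)^2e^{s(\gamma)}\leq1,\qquad\sum_\gamma\mu'(\gamma^-)^2e^{-s'(\gamma)}\leq16 . \]
By the Cauchy--Schwarz inequality, the probability of a clean oriented path from $b$ to $w$ is at most
\begin{equation}\label{pathbound}
\sum_\gamma\mu(\gamma^+)\mu'(\gamma^-)\leq4e^{(\psi(w)-\psi(b))/2}.
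\end{equation}

After dropping at most one edge at each end, any oriented path runs from a black vertex to a white one. We may use \eqref{pathbound} both with $\psi=\varphi^1-\varphi'^2$ and with $\psi=\varphi^2-\varphi'^1$. Suppose that one of $b,w$ is near $nx$ and the other is near $n'x$, where $n\leq0\leq n'$. By \eqref{line}, one of the two choices gives $\psi(w)-\psi(b)=-(\tau+o(1))(n'-n)$. The resulting bounds are summable over $n$ and $n'$, and the Borel--Cantelli lemma applies.
\end{proof}

The next proof uses a local modification in the spirit of Burton and Keane \cite{BuK} and Sheffield \cite{Sh}.

\begin{lemma}\label{noinf}
If a pair is $\Gamma$-stationary and $\omega=\omega'$, then almost surely $D\triangle D'$ has no infinite component.
\end{lemma}

\begin{proof}
All paths are clean. By Lemma \ref{arcs}, the coordinate perpendicular to $x$ tends to $+\infty$ or $-\infty$ along each end of an infinite path. If the two signs agree, this coordinate has an extremum on the path, attained at finitely many vertices. We can then select one vertex of the path in a translation-covariant way. If every vertex of the path sends unit mass to the selected one, that vertex receives infinite mass. By stationarity this has probability zero. Thus, almost surely,
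\begin{equation}\label{cross}
\text{every infinite path crosses $\dl$ a finite, odd number of times.}
\end{equation}
In particular, each infinite path separates the two ends of $\dl$, and these paths are linearly ordered.

Suppose that infinite paths exist with positive probability, and work on this event. Mark the first crossing along $\dl$ of each infinite path. The marks are stationary under $x$, so the number of marks between $0$ and $nx$ grows linearly in $n$.

The faces along one side of an infinite path form a connected set on which $u$ is constant. No loop surrounds them, so $u$ takes the same value on the facing sides of two consecutive paths. If all infinite paths had the same orientation, $u$ would therefore grow linearly along $\dl$. This is impossible, since $h$ and $h'$ both have slope $p$. So two consecutive paths have opposite orientations. Let $U$ be the region between them. After exchanging the two copies if necessary, $u$ equals some integer $k-1$ on their inner sides and $k$ on their outer sides. By \eqref{cross}, $U$ contains finitely many faces of $\dl$.

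On the square $[-n,n]^2$, replace $h$ by the largest height function with the same boundary values. Let $\tilde u\geq u$ be the new difference. Since $p\in\N^\circ$, estimate \eqref{room} shows that for large $n$ we have $\tilde u\geq k$ on all faces of $\dl$ in $U$.

A distant ray of one of our two paths is unchanged. It belongs to an infinite path $\gamma$ of the new configuration, with $\tilde u=k-1$ along one side. The faces along this side form a connected set that meets $U$ and on which $u\leq k-1$. This set cannot leave $U$, because $u=k$ just outside $U$. Hence it contains no face of $\dl$, and $\gamma$ does not cross $\dl$.

For some deterministic $n$ this happens with positive probability. By the Gibbs property, the law of the modified configuration is absolutely continuous with respect to the original law. This contradicts \eqref{cross}.
\end{proof}

\begin{lemma}\label{mixing}
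The law of $D$, averaged over the quadruple, is mixing under translation by $x$.
\end{lemma}

\begin{proof}
Take two copies of the quadruple that are conditionally independent given a common $\omega$. Lemmas \ref{noinf} and \ref{swap} give $\mu=\mu'$. Hence $\mu$ is a function of $\omega$.

Let $f,g$ be bounded local functions, and let $g_n$ be the translate of $g$ by $nx$. By Lemma \ref{swap}, the covariance of $f$ and $g_n$ under $\mu$ is at most a constant times the probability that a loop of $D\triangle D'$ meets both supports. This tends to zero. Since $\PP$ is mixing, $\E\big[\mu[f]\,\mu[g_n]\big]\to\E\mu[f]\cdot\E\mu[g]$.
\end{proof}

\subsection{Resampling a half-plane}

\begin{lemma}\label{half}
Suppose that a pair is stationary under $x$, and that $\omega=\omega'$ on all edges with both endpoints in $V^+$. Then the family $(u(nx)-u(0))_{n\geq1}$ is tight. The same holds with $V^-$ in place of $V^+$.
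\end{lemma}

\begin{proof}
Each edge of $D\triangle D'$ that crosses $\dl$ continues into $V^+$ as a clean path. We call this path an excursion. It either returns to $\dl$ through another crossing edge, or it is infinite.

Suppose that the expected number $\rho$ of infinite excursions starting in one period of $\dl$ is positive. Choose $y$ pointing into $V^+$ such that $x,y$ is a basis of $\Gamma$. By Lemma \ref{arcs}, each infinite excursion crosses $\dl+ky$, for all $k$ larger than a deterministic constant. Distinct excursions are disjoint. By stationarity under $x$, the expected number of edges in one period of $\dl+ky$ that belong to infinite components is at least $\rho$.

Average the laws of the pair translated by $-ky$ over $1\leq k\leq K$, and take a subsequential limit as $K\to\infty$. The marginals are fixed and $(\mu,\mu')\mapsto\mu\otimes\mu'$ is continuous, so the limit is again a pair. It is $\Gamma$-stationary and has $\omega=\omega'$. For each $r$, the event that an edge belongs to a component with at least $r$ edges is local. So the limit has an infinite component with positive probability, contradicting Lemma \ref{noinf}.

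Thus all excursions are finite. The difference $u(nx)-u(0)$ is a signed count of the crossings of $\dl$ between $0$ and $nx$. The two ends of an excursion have opposite signs. Hence $|u(nx)-u(0)|\leq N_0+N_n$, where $N_n$ is the number of excursions with one end before $nx$ and the other after it. By Lemma \ref{arcs}, $N_0$ is finite almost surely, and $N_n$ has the law of $N_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\omega$ and $\omega''$ be independent with law $\PP$. Let $\omega'$ equal $\omega$ on the edges with both endpoints in $V^+$, and $\omega''$ on all other edges. Since the weights are independent, $\omega'$ also has law $\PP$. Given these three environments, complete each one independently to a quadruple, and sample height functions $h,h',h''$. Then $h$ and $h''$ are independent.

Put $S_n=h(nx)-h(0)$, and define $S'_n$ and $S''_n$ in the same way. Lemma \ref{half} applies to $(h,h')$ in $V^+$ and to $(h',h'')$ in $V^-$. So $S_n-S''_n$ is tight. By independence, $S_n-a_n$ is tight, where $a_n$ is a median of $S_n$. By stationarity, $a_{n+n'}-a_n-a_{n'}$ is bounded. Hence $a_n=n\alpha+O(1)$ for some $\alpha$, and $\alpha=p\cdot x$ because $h$ has slope $p$.

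Let $T$ be the translation by $x$. We use Schmidt's theorem \cite{Sch}: over an ergodic probability-preserving transformation, a real measurable function whose ergodic sums are tight is a coboundary. It gives a measurable $g$ with $S_1-\alpha=g\circ T-g$. Since $S_1$ is an integer, $e^{2\pi ig}$ is an eigenfunction of $T$ with eigenvalue $e^{-2\pi i\alpha}$. By Lemma \ref{mixing}, this eigenvalue is $1$. Therefore $p\cdot x\in\Z$.
\end{proof}

\subsection{The phase diagram}

\begin{corollary}\label{phase}
Let $m=1$. Then $F\in C^1(\R^2)$, and $\nabla\sigma$ is a homeomorphism from $\N^\circ$ onto an open set $\mathcal A$, with inverse $\nabla F$. The complement of $\mathcal A$ is the disjoint union of the four closed convex sets $\partial\sigma(p)$, possibly empty, where $p$ is a corner of $\N$. Every segment on which $F$ is affine lies in one of these four sets.
\end{corollary}

\begin{proof}
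By Theorems \ref{LLN} and \ref{main}, $\nabla\sigma$ is continuous and injective on $\N^\circ$. So it is a homeomorphism onto an open set.

Let $\sigma_0$ be the surface tension for the deterministic weights $\E\omega_e$. Since $\log Z$ is convex in $\omega$, we have $\sigma\leq\sigma_0$. The number of height functions with boundary values $[p\cdot x]$ is $e^{(\operatorname{ent}(p)+o(1))n^2}$, where $\operatorname{ent}(p)\to0$ as $p\to\partial\N$ \cite{CKP}. Truncation, Hoeffding's inequality and a union bound then show that $\sigma=\sigma_0$ on $\partial\N$. Hence $\partial\sigma(p)\subset\partial\sigma_0(p)$ for $p\in\partial\N$.

For the deterministic model, the gradient of the free energy takes values only in $\N^\circ$ and at the four corners \cite{KOS}. So $\partial\sigma(p)$ is empty at the other boundary points. For each $B$, the convex set $\partial F(B)=\{p:B\in\partial\sigma(p)\}$ is therefore a single interior point or a single corner. If $F$ is affine on a segment, then $\nabla F$ is constant on it. By Theorem \ref{main}, its value must be a corner.
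\end{proof}

\begin{remark}[The Aztec diamond]
Let $m=1$. The rescaled boundary heights of the Aztec diamond are those of $f_0=x_1+x_2-x_1x_2$. For admissible $f$ with these boundary values and $0<\eta<1$, the function $(1-\eta)f+\eta f_0$ has gradient in $\N^\circ$ almost everywhere. So Lemma \ref{profile} shows that the rescaled height function concentrates, in probability, on the minimizers of $\int\sigma(\nabla f)$. By Theorem \ref{main}, a minimizer is a weak solution of $\operatorname{div}\nabla\sigma(\nabla f)=0$ on every open set where $\nabla f$ stays in a compact subset of $\N^\circ$.
\end{remark}

\section{Long paths at every scale}\label{S6}

In this section $m=1$. Let $\omega\mapsto\mu^\omega$ be any measurable, translation-covariant family of Gibbs measures with mean slope $p$, meaning that $\E\mu^\omega[h(x)-h(0)]=p\cdot x$ for $x\in\Z^2$. Such a family exists for every $p\in\N^\circ$. To get one, take a limit of the torus measures with $B\in\partial\sigma(p)$, use Lemma \ref{slope}, and condition on $\omega$.

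Let $\Lambda_r=[-r,r]^2$. Let $\omega,\omega'$ have law $\PP$, agree in $\Lambda_r$, and be independent outside it. Sample $D$ and $D'$ independently from $\mu^\omega$ and $\mu^{\omega'}$. Define $\delta(r)$ as the probability that $D\triangle D'$ contains a path inside $\Lambda_r$ of $\ell^\infty$-diameter at least $r/10$.

\begin{theorem}\label{paths}
There are absolute constants $c,r_0>0$ such that $\delta(r)\geq c\dist(p,\Z^2)$ for all integers $r\geq r_0$.
\end{theorem}

This is an obstruction of Lieb--Schultz--Mattis type \cite{LSM}. Height functions have been used in a related way to exclude rapidly decorrelating colorings and finitely dependent tilings \cite{HSW,CT}. The argument below works at a single scale.

\begin{proof}
Write $\delta=\delta(r)$. We use $\approx$ for equality outside an event of probability at most $C\delta$, where $C$ is an absolute constant. We may assume that $\delta$ is smaller than any fixed absolute constant.

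Call a loop \emph{small} if its diameter is less than $r/10$. Let $k_z(h,h')$ be the value of $h-h'$ at $z$ after the contributions of all small loops are removed. Call $h,h'$ \emph{close at $z$} if $D\triangle D'$ has no path of diameter at least $r/10$ inside $z+\Lambda_{r/2}$. In that case $k_y(h,h')=k_z(h,h')$ for all $y\in z+\Lambda_{r/3}$.

\emph{Step 1.} Let three environments, each with law $\PP$, agree in $z+\Lambda_r$. Let $h^1,h^2,h^3$ be conditionally independent samples. We claim that they are pairwise close at $z$ outside an event of probability $C\delta$, and that
\begin{equation}\label{cocycle}
k_z(h^1,h^3)\approx k_z(h^1,h^2)+k_z(h^2,h^3).
\end{equation}
Let $\nu_z$ be the conditional expectation of $\mu^\omega$ given the weights in $z+\Lambda_r$. By Lemma \ref{swap} and convexity, the expected total variation distance between $\mu^\omega$ and $\nu_z$ on $z+\Lambda_{r/2}$ is at most $\delta$. So we may assume that the $h^i$ are independent samples from $\nu_z$. Closeness then follows from the definition of $\delta$.

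Exchange $D^1$ and $D^2$ along the small loops that meet $z+\Lambda_{r/10}$. This preserves the joint law. The new function $\tilde h^1$ equals $h^1$ outside $z+\Lambda_{r/5+1}$. If $h^1,h^2$ are close at $z$, it equals $h^2+k_z(h^1,h^2)$ in $z+\Lambda_{r/10}$. With $y=z+\lfloor r/3\rfloor e_1$, we get
\[ k_z(h^1,h^2)+k_z(h^2,h^3)\approx k_z(\tilde h^1,h^3)\approx k_y(\tilde h^1,h^3)=k_y(h^1,h^3)\approx k_z(h^1,h^3). \]

\emph{Step 2.} Sample $h$ from $\mu^\omega$. For each $z\in\Z^2$, independently sample $g_z$ from $\nu_z$, normalized by $g_z(z)=0$. Let $X_z$ consist of $g_z$ and the weights in $z+\Lambda_r$, translated by $-z$. For points at mutual distance greater than $2r$, the $X_z$ are i.i.d. For $10r\leq n\leq40r$ and $z=ne_1$, set
\[ Y_n=k_z(h,g_z)-k_0(h,g_0). \]
Then $|Y_n|\leq Cr$. Also $\E Y_n=np_1$, because the law of $k_z(h,g_z)-h(z)$ does not depend on $z$.

We claim that $Y_n\approx f_n(X_0,X_z)$ for some integer-valued function $f_n$ with $|f_n|\leq Cr$. Let $(\omega^*,h^*)$ be a copy of $(\omega,h)$, conditionally independent given $(X_0,X_z)$. Let $\omega^\dagger$ equal $\omega$ in the upper half-plane and $\omega^*$ in the lower one, and sample $h^\dagger$ from $\mu^{\omega^\dagger}$.

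The environments $\omega$ and $\omega^\dagger$ agree in $y+\Lambda_r$ for every $y$ on the broken line through $0$, $re_2$, $z+re_2$, $z$. Closeness at a bounded number of these points gives $k_0(h,h^\dagger)\approx k_z(h,h^\dagger)$. By \eqref{cocycle}, $Y_n\approx Y_n^\dagger$. A broken line in the lower half-plane gives $Y_n^\dagger\approx Y_n^*$. So $Y_n\approx Y_n^*$, and we take for $f_n$ a most likely value of $Y_n$ given $(X_0,X_z)$.

\emph{Step 3.} Let $X,X',X'',X'''$ be independent copies of $X_0$. For $n,n'\in[10r,20r]$, Step 2 gives
\begin{equation}\label{add}
f_n(X,X')+f_{n'}(X',X'')\approx f_{n+n'}(X,X'').
\end{equation}
Exchanging $n$ and $n'$ and subtracting, we obtain
\[ (f_n-f_{n'})(X,X')\approx(f_n-f_{n'})(X',X'')\approx(f_n-f_{n'})(X'',X'''). \]
The first and last terms are independent. So $f_n-f_{n'}\approx a(n,n')$ for a deterministic integer $a(n,n')$.

Since $C\delta<1$, an approximate identity between constants is exact. Thus $a(n,n')+a(n',n'')=a(n,n'')$. Comparing \eqref{add} for $(n+1,n')$ and $(n,n'+1)$ shows that $a(n+1,n)$ is an integer $a$ that does not depend on $n$. Therefore $f_{20r}-f_{10r}\approx10ra$. Taking expectations gives $10rp_1=10ra+O(r\delta)$, so $\dist(p_1,\Z)\leq C\delta$. The same argument applies to $p_2$.
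\end{proof}

\end{document}
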